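\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\smallsection}[1]{\medskip\noindent\textbf{#1.}}

\title[Time-periodic waves with trapping]{Resonances of time-periodic wave equations\\ with trapped rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study waves outside a periodically moving obstacle, or in a time-periodic metric, without the nontrapping assumption. We show that the Floquet resolvent is always meromorphic in the upper half-plane. Modulo $\mathcal O(\varepsilon^{-N})$ Floquet solutions, every finite energy wave grows more slowly than $e^{\varepsilon t}$ in $L^2$, although trapped rays can make its energy grow at a fixed exponential rate. In odd dimensions and with no obstacle, we continue the resolvent to the whole plane and prove a full resonance expansion, assuming only that no trapped ray has bounded frequency. The appendix gives a class of metrics satisfying this condition, some of which are trapping.
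\end{abstract}

\maketitle

\addtocounter{section}{1}

This paper concerns the long time behavior of waves in a medium which changes periodically in time. Let $\Omega\subset\mathbb R^n$ be an open set whose boundary is smooth and lies in the ball $B=\{|x|<r_0\}$; we allow $\Omega=\mathbb R^n$. On $\mathbb R\times\Omega$ consider the operator
\begin{equation}\label{e:P}
Pu=\partial_t(a\,\partial_tu+b\cdot\nabla u)+\Div(b\,\partial_tu-c\nabla u)+qu
\end{equation}
with Dirichlet boundary conditions. The coefficients are real, smooth on $\mathbb R^{1+n}$, and $2\pi$-periodic in $t$. We assume that $a>0$, that $c$ is a positive definite symmetric matrix, and that $(a,b,c,q)=(1,0,I,0)$ for $|x|\geq r_0$.

This includes the usual wave equation outside a moving obstacle. Suppose that the exterior of the obstacle at time $t$ is $\Psi_t(\Omega)$, where $\Psi_t$ is a smooth periodic family of diffeomorphisms, equal to the identity outside $B$, with $|\partial_t\Psi_t|<1$. Pulling back $\partial_t^2-\Delta$ and multiplying by the Jacobian gives an operator of the form~\eqref{e:P}.

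Let $E$ be the forward solution operator of $P$ and put $\mathbb T=\mathbb R/2\pi\mathbb Z$. The \emph{Floquet resolvent}
\begin{equation}\label{e:resolvent}
\mathcal R(\sigma)F=e^{i\sigma t}E(e^{-i\sigma t}F),\qquad F\in L^2(\mathbb T\times\Omega),
\end{equation}
is holomorphic when $\Im\sigma$ is large. Poles of its meromorphic continuation, where one exists, are called resonances. They are periodic under $\sigma\mapsto\sigma+1$, and they produce \emph{Floquet solutions} of $Pv=0$:
$$
v=e^{-i\sigma t}\sum_{l=0}^{l_0}t^lv_l(t,x),\qquad v_l\text{ periodic in }t.
$$
Our main result makes no assumption on the rays of $P$.

\begin{theo}\label{t:upper}
The operator $\mathcal R(\sigma)$ on $L^2(\mathbb T\times\Omega)$ continues meromorphically to $\{\Im\sigma>0\}$, with poles of finite rank. For $\varepsilon\in(0,1)$ we have, counting multiplicities,
\begin{equation}\label{e:count}
\#\{\sigma\text{ resonance},\ 0\leq\Re\sigma<1,\ \Im\sigma\geq\varepsilon\}\leq C\varepsilon^{-10n-12}.
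\end{equation}
Moreover, there is a space $\mathcal E_\varepsilon$ of dimension at most $C\varepsilon^{-10n-12}$, spanned by Floquet solutions with $\Im\sigma>0$, with the following property. For each solution $u$ of $Pu=0$ with Cauchy data $f\in H^1_0(\Omega)\times L^2(\Omega)$, there exists $v\in\mathcal E_\varepsilon$ such that
\begin{equation}\label{e:expansion-1}
\int_0^\infty e^{-2\varepsilon t}\|u(t)-v(t)\|_{L^2(\Omega)}^2\,dt\leq C_\varepsilon\|f\|^2_{H^1\times L^2}.
\end{equation}
\end{theo}

In particular, if there are no resonances in the upper half-plane, then no finite energy wave grows exponentially in the sense of~\eqref{e:expansion-1}. We do not claim that the exponent in~\eqref{e:count} is sharp.

Theorem~\ref{t:upper} compares with earlier work as follows (see~\cite{PetkovBook} for background):

\noindent 1. Cooper--Strauss~\cite{CS} defined resonances and proved expansions of waves for periodically moving bodies in odd dimensions. Vainberg~\cite{Vainberg} treated general periodic media. Bony--Petkov~\cite{BP} described resonances as poles of the cutoff resolvent of the monodromy operator, that is, of the propagator over one period. These results assume that there is no trapping, which makes the localized propagator compact for large times.

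\noindent 2. A trapped ray can gain energy during each period. Popov--Rangelov~\cite{PR} used this to prove exponential growth of local energy outside moving obstacles, and Colombini--Rauch~\cite{CR} obtained exponential growth for smooth metrics. Petkov~\cite{PetkovSurvey} discusses the trapping case and makes conjectures on the cutoff resolvent outside the unit disk, which corresponds to $\Im\sigma>0$. To our knowledge, no discreteness result was available there for general trapping. The works just cited use the energy norm, so they do not conflict with Theorem~\ref{t:upper}. Rather, the theorem shows that the exponential growth they describe is visible in $L^2$ only through a discrete set of Floquet solutions.

\noindent 3. The space $\mathcal E_\varepsilon$ cannot be omitted: Colombini--Petkov--Rauch~\cite{CPR} constructed exponentially growing solutions for a nonnegative periodic potential, where there is no trapping.

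\noindent 4. The half-plane in Theorem~\ref{t:upper} cannot be enlarged in general. A static obstacle with an elliptic trapped ray has resonances converging to the real axis~\cite{TZ}, and modulo $\mathbb Z$ these have a real accumulation point.

\smallsection{Outline of the proof of Theorem~\ref{t:upper}}
In geometrical optics the energy of a wave packet changes along a ray, but the ratio of energy to frequency is conserved. This ratio is the wave action~\cite{BG}, and it has the strength of a squared $H^{1/2}$ norm. We use it without referring to rays, so that reflections and glancing cause no difficulty.

Let $D=i\partial_t$ on $\mathbb T$. The energy estimate comes from pairing $e^{i\sigma t}Pe^{-i\sigma t}u$ with $(D+\sigma)u$. It produces a positive term proportional to $\Im\sigma$, and commutators of $D$ with the coefficients, which have the same order. We pair instead with $(D+\sigma)|D|^{-1}u$, regularized near $D=0$. This lowers the order of the positive term by one. The new multiplier is asymptotic to the sign of $D$, so the order of the commutators drops by two. Thus they are compact errors for every $\Im\sigma>0$; see Proposition~\ref{l:garding}. The use of the Hilbert transform in time as a multiplier goes back to Kaplan~\cite{Kaplan} for parabolic equations.

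Adding a damping term of order zero removes the error and gives an invertible operator (Proposition~\ref{l:damped}). Its inverse is an approximate inverse for the original operator, with a remainder of essentially polynomial rank in $1/\varepsilon$. We count resonances by applying Jensen's formula to the determinant of this remainder, as is customary for static problems~\cite{DZ}.

\smallsection{Continuation to the whole plane}
Now let $\Omega=\mathbb R^n$. By a \emph{ray} we mean a null bicharacteristic of $P$ parametrized by $t$; we write it as $(x(t),\xi(t))$, with $\xi\neq0$. A ray is \emph{trapped} if $x(t)$ is bounded on $\mathbb R$. We assume that
\begin{equation}\label{e:H}
\sup_{t\in\mathbb R}|\xi(t)|=\infty\quad\text{for every trapped ray.}
\end{equation}
For a static medium, \eqref{e:H} says that there is no trapping. For a periodic medium it is strictly weaker, and it requires no hyperbolicity of the trapped set.

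\begin{theo}\label{t:plane}
Assume that $n\geq3$ is odd, $\Omega=\mathbb R^n$, and~\eqref{e:H} holds. Then $\mathcal R(\sigma):C_0^\infty(\mathbb T\times\mathbb R^n)\to\mathcal D'(\mathbb T\times\mathbb R^n)$ continues meromorphically to $\mathbb C$, with poles of finite rank.

Moreover, for each $A>0$ there exist $s\leq C(1+A)$ and a finite dimensional space $\mathcal E$, spanned by distributional Floquet solutions, with the following property. For each solution $u$ with Cauchy data $f\in H^{s+1}\times H^s$ supported in a fixed compact set, there exists $v\in\mathcal E$ such that for all $\psi\in C_0^\infty(\mathbb R^n)$,
\begin{equation}\label{e:expansion-2}
\|\psi(u(t)-v(t))\|_{H^{-s}}\leq C_{A,\psi}e^{-At}\|f\|_{H^{s+1}\times H^s},\qquad t\geq0.
\end{equation}
\end{theo}

For instance, \eqref{e:H} holds when $a=1$, $b=0$, and $2c-x\cdot\nabla_xc$ is positive definite, however large $\partial_tc$ may be. The Appendix proves this and shows that such metrics can have trapped rays. We do not prove Theorem~\ref{t:plane} for obstacles or in even dimensions, and we do not know whether~\eqref{e:H} can be weakened.

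The proof uses a Sobolev norm of positive order where the frequency is decreasing and of negative order where it is increasing. This idea comes from the theory of Ruelle resonances, see Baladi--Tsujii~\cite{BT} and Faure--Roy--Sj\"ostrand~\cite{FRS}. It is also related to the treatment of the red-shift at event horizons by Vasy~\cite{Vasy}.

\section{Wave action estimates}

In this section we prove a G\aa rding inequality for the conjugated operator $P(\sigma)=e^{i\sigma t}Pe^{-i\sigma t}$ and use it to invert a damped version of $P(\sigma)$.

\subsection{Function spaces}
Write $\langle\bullet,\bullet\rangle$ and $\|\bullet\|$ for the inner product and norm of $L^2=L^2(\mathbb T\times\Omega)$; the former is linear in the first argument. The operator $D=i\partial_t$ multiplies $e^{-ikt}$ by $k$. With $S=D+\sigma$ and $Z=-ib\cdot\nabla$ we have
\begin{equation}\label{e:form}
\langle P(\sigma)u,v\rangle=-\langle aSu,S^*v\rangle+\langle Zu,S^*v\rangle+\langle Su,Zv\rangle+\langle c\nabla u,\nabla v\rangle+\langle qu,v\rangle.
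\end{equation}
For a constant $k_0\geq1$ to be chosen below, put
$$
w=(D^2+k_0^2)^{-1/2},\qquad m=Sw,\qquad
\|u\|_X^2=\|w^{-1/2}u\|^2+\|w^{1/2}\nabla u\|^2.
$$
Let $X_N$ be the space of trigonometric polynomials in $t$ of degree at most $N$ with coefficients in $H^1_0(\Omega)$. Let $X_\infty=\bigcup_NX_N$, and let $X$ be the completion of $X_\infty$. Then $X\subset L^2\subset X^*$. For $u\in X$ and $F\in X^*$, the equation $P(\sigma)u=F$ means that~\eqref{e:form} equals $\langle F,v\rangle$ for all $v\in X_\infty$.

By the energy estimate for the mixed problem~\cite[\S24.1]{Ho}, there is $\varepsilon_*\geq1$ such that finite energy solutions are $\mathcal O(e^{\varepsilon_*t})$ in $H^1\times L^2$. Hence for $\Im\sigma>\varepsilon_*$ the operator~\eqref{e:resolvent} is holomorphic $L^2\to X$ and satisfies $P(\sigma)\mathcal R(\sigma)F=F$. We work in the region
$$
\Sigma=\{|\Re\sigma|\leq2,\ 0<\Im\sigma\leq\varepsilon_*+2\}.
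$$
There the symbol of $m$ satisfies
\begin{equation}\label{e:m-bounds}
C^{-1}\Im\sigma\leq|m(k)|\leq C,\qquad |m(k+1)-m(k)|\leq Cw(k)^2,
\end{equation}
with $C$ depending on $k_0$.

\begin{lemm}\label{l:commutator}
Let $\gamma$ be an entry of $a$, $b$, $c$, or $q$, and let $\alpha,\alpha'\in[0,2]$. If $\varphi:\mathbb Z\to\mathbb C$ satisfies $|\varphi(k+1)-\varphi(k)|\leq w(k)^{\alpha+\alpha'}$, then
$$
|\langle[\varphi(D),\gamma]u,v\rangle|\leq C\|1_Bw^\alpha u\|\,\|1_Bw^{\alpha'}v\|,
$$
where $C$ does not depend on $\varphi$ or $k_0$.
\end{lemm}
\begin{proof}
For fixed $x$, the commutator has matrix $(\varphi(k)-\varphi(l))\gamma_{k-l}(x)$, where $\gamma_j$ are the Fourier coefficients of $\gamma$. It vanishes for $x\notin B$. Since $w(j)\leq(1+|j-l|)w(l)$, we have
$$
|\varphi(k)-\varphi(l)|\leq(1+|k-l|)^5w(l)^\alpha w(k)^{\alpha'}.
$$
The $\gamma_j$ decay rapidly in $j$, uniformly in $x$, so Schur's test applies.
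\end{proof}

We have $|w(k+1)-w(k)|\leq2w(k)^2$. Thus Lemma~\ref{l:commutator} applies to $w/2$, and in particular $\|w\gamma u\|\leq C\|wu\|$.

\subsection{A G\aa rding inequality}
Fix $\chi,\chi_1\in C_0^\infty(\mathbb R^n;[0,1])$ such that $\chi=1$ on $B$ and $\chi_1=1$ on $\supp\chi$.

\begin{prop}\label{l:garding}
There exist $k_0,C_1,C_2,c_0>0$ such that for all $\sigma\in\Sigma$ and $u\in X_\infty$,
\begin{equation}\label{e:garding}
\Re\langle P(\sigma)u,Mu\rangle\geq c_0(\Im\sigma)^3\|u\|_X^2-C_2\|\chi_1u\|^2,\qquad
M:=-im+C_1\chi^2w^2.
\end{equation}
\end{prop}
\begin{proof}
We first prove the elliptic estimate
\begin{equation}\label{e:elliptic}
\Re\langle P(\sigma)u,\chi^2w^2u\rangle\geq c_1\|\chi w\nabla u\|^2-C\|\chi_1u\|^2,\qquad c_1>0.
\end{equation}
The main term in~\eqref{e:form} is
$$
\langle c\nabla u,\chi^2w^2\nabla u\rangle=\langle c\chi w\nabla u,\chi w\nabla u\rangle+\langle[w,c]\chi\nabla u,\chi w\nabla u\rangle.
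$$
By Lemma~\ref{l:commutator} and since $w\leq k_0^{-1}$, the last term is at most $Ck_0^{-1}\|\chi w\nabla u\|^2$ in absolute value, with $C$ independent of $k_0$. Fix $k_0$ so large that this is absorbed by the first term. From now on constants may depend on $k_0$.

In each of the remaining terms we move one factor $w$ to the left argument, and we use that $w\gamma w^{-1}$, $wS$, and $wS^*$ are bounded. These terms contain at most one gradient of $u$, so they are bounded by
$$
C\|\chi_1u\|\big(\|\chi w\nabla u\|+\|\chi_1u\|\big).
$$
This proves~\eqref{e:elliptic}.

We next compute $\Im\langle P(\sigma)u,mu\rangle$. Put $\eta=\Im\sigma$ and $v=Su$, and let $h=(D+\Re\sigma)w$. Then $h$ is self-adjoint, $m=h+i\eta w$, and $S^*mu=(h-i\eta w)v$. The first and fourth terms of~\eqref{e:form} contribute
\begin{align*}
\Im\big(-\langle av,S^*mu\rangle\big)&=-\Im\langle av,hv\rangle-\eta\Re\langle av,wv\rangle,\\
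\Im\langle c\nabla u,m\nabla u\rangle&=\Im\langle c\nabla u,h\nabla u\rangle-\eta\Re\langle c\nabla u,w\nabla u\rangle.
\end{align*}
The second and third terms together contribute
$$
\Im\big(\langle mZu,v\rangle+\langle v,Zmu\rangle\big)=\Im\langle[m,Z]u,v\rangle.
$$
Now $2i\Im\langle av,hv\rangle=\langle[h,a]v,v\rangle$, and
$$
\langle av,wv\rangle=\langle aw^{1/2}v,w^{1/2}v\rangle+\langle[w^{1/2},a]v,w^{1/2}v\rangle.
$$
The same identities hold with $c,\nabla u$ in place of $a,v$. The first differences of the symbols of $h$ and $m$ are $\mathcal O(w^2)$, and those of $w^{1/2}$ are $\mathcal O(w^{3/2})$. By Lemma~\ref{l:commutator}, all of these commutator terms are therefore bounded by $C(\|1_Bwv\|^2+\|1_Bw\nabla u\|^2)$. Also $\|1_Bwv\|\leq C\|1_Bu\|$ and $|\langle qu,mu\rangle|\leq C\|1_Bu\|^2$. Since $\Re\langle P(\sigma)u,-imu\rangle=-\Im\langle P(\sigma)u,mu\rangle$, we obtain
\begin{equation}\label{e:action}
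\begin{aligned}
\Re\langle P(\sigma)u,-imu\rangle\geq{}& c_2\eta\big(\|w^{1/2}Su\|^2+\|w^{1/2}\nabla u\|^2\big)\\
&-C\big(\|1_Bu\|^2+\|1_Bw\nabla u\|^2\big)
\end{aligned}
\end{equation}
with $c_2>0$. By~\eqref{e:m-bounds}, $\|w^{1/2}Su\|\geq C^{-1}\eta\|w^{-1/2}u\|$. Adding a large multiple $C_1$ of~\eqref{e:elliptic} to~\eqref{e:action} gives~\eqref{e:garding}.
\end{proof}

\subsection{The damped operator}
For $\varepsilon\in(0,1)$ put $\Sigma_\varepsilon=\Sigma\cap\{\Im\sigma\geq\varepsilon/2\}$.

\begin{prop}\label{l:damped}
There exists $\Lambda\in[1,C\varepsilon^{-2}]$ such that the operator
$$
\widetilde P(\sigma)=P(\sigma)-i\Lambda\chi_1^2m
$$
has the following property. For each $\sigma\in\Sigma_\varepsilon$ and $F\in X^*$, the equation $\widetilde P(\sigma)u=F$ has a unique solution $u=\widetilde{\mathcal R}(\sigma)F\in X$. The family $\widetilde{\mathcal R}(\sigma)$ is holomorphic in the interior of $\Sigma_\varepsilon$, and $\|\widetilde{\mathcal R}(\sigma)\|_{X^*\to X}\leq C\varepsilon^{-3}$.
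\end{prop}
\begin{proof}
Since $\Re(-im(k))=w(k)\Im\sigma>0$, we get from~\eqref{e:m-bounds}
$$
\Re\langle-i\chi_1^2mu,Mu\rangle=\|\chi_1mu\|^2+C_1\Re\langle-im\chi u,w^2\chi u\rangle\geq C^{-1}\varepsilon^2\|\chi_1u\|^2.
$$
Take $\Lambda$ to be a large multiple of $\varepsilon^{-2}$. Then~\eqref{e:garding} gives
\begin{equation}\label{e:coercive}
\Re\langle\widetilde P(\sigma)u,Mu\rangle\geq C^{-1}\varepsilon^3\|u\|_X^2,\qquad u\in X_\infty.
\end{equation}
The operator $M$ is bounded on $X$ uniformly in $\sigma$. It multiplies the $k$-th Fourier coefficient by a smooth function of $x$ which is constant near infinity and has positive real part. Hence it is invertible on each $X_N$.

By the Lax--Milgram lemma for the form $\langle\widetilde P(\sigma)u,Mv\rangle$, there is a unique $u_N\in X_N$ such that $\langle\widetilde P(\sigma)u_N,v\rangle=\langle F,v\rangle$ for all $v\in X_N$. It is holomorphic in $\sigma$ and satisfies $\|u_N\|_X\leq C\varepsilon^{-3}\|F\|_{X^*}$. Any weak limit point of $u_N$ solves $\widetilde P(\sigma)u=F$.

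For uniqueness, assume that $u\in X$ and $\widetilde P(\sigma)u=0$. Let $\varphi_N=\varphi(D/N)$, where $\varphi\in C_0^\infty(\mathbb R)$ equals $1$ near $0$. Then $\widetilde P(\sigma)\varphi_Nu=[P(\sigma),\varphi_N]u$. By Lemma~\ref{l:commutator} with $\alpha=\alpha'=\frac12$, these commutators are bounded $X\to X^*$ uniformly in $N$. On an element of $X_\infty$ they equal $(1-\varphi_N)P(\sigma)$ for large $N$, which tends to $0$ in $X^*$. By density they tend to $0$ on all of $X$. Applying~\eqref{e:coercive} to $\varphi_Nu$, we see that $u=0$.

It follows that the whole sequence $u_N$ converges weakly. Being a bounded limit of holomorphic functions of $\sigma$, the solution is holomorphic.
\end{proof}

\section{Propagation along trapped rays}

Throughout this section we make the assumptions of Theorem~\ref{t:plane}. We construct a space on which the localized propagator is compact up to a small error. We then show that waves which leave a large ball contribute only smoothing terms.

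\subsection{Geometry and dynamics}
The characteristic set of $P$ has two components. Accordingly, let $Y=S^*\mathbb R^n\times\{+,-\}$, and let $\kappa:Y\to Y$ be the map which follows the corresponding ray from $t=0$ to $t=2\pi$. For $y\in Y$, choose a representative $(x_0,\xi_0)$ and write $(x_k,\xi_k)$ for its ray at time $2\pi k$. The ratios $|\xi_k|/|\xi_0|$ depend only on $y$.

Put $r_1=r_0+2\pi+1$ and $B_j=\{|x|<r_1+j\}$. Rays are straight lines outside $B$, so a ray which leaves one of these balls never returns to it. The next lemma is a version of the classical fact that a linear cocycle with no bounded orbits has exponential growth~\cite{SS}.

\begin{lemm}\label{l:convex}
For all large $L$, each ray with $x_0,x_{2L}\in\overline B_5$ satisfies
\begin{equation}\label{e:convex}
|\xi_L|\leq\tfrac14\big(|\xi_0|+|\xi_{2L}|\big).
\end{equation}
\end{lemm}
\begin{proof}
There is $L_0$ such that every ray with $x_k\in\overline B_5$ for $|k|\leq L_0$ satisfies $\max_{|k|\leq L_0}|\xi_k|>2|\xi_0|$. Otherwise, normalizing $|\xi_0|=1$ and passing to a limit, we would get a trapped ray with $|\xi_k|\leq2$ for all $k\in\mathbb Z$, contrary to~\eqref{e:H}.

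Now start at $k=L$. As long as $L_0\leq k\leq2L-L_0$, we can change $k$ by at most $L_0$ so that $|\xi_k|$ more than doubles. This process stops after at least $L/L_0-1$ steps, at an index within $L_0$ of $0$ or $2L$. The frequency changes by a bounded factor over $L_0$ periods, so
$$
2^{L/L_0}|\xi_L|\leq C\max(|\xi_0|,|\xi_{2L}|).
$$
This gives~\eqref{e:convex} for large $L$.
\end{proof}

Fix such an $L$ and put $N=2L$; we also require that $2\pi N>r_1+5$. Define the open sets
$$
Y_{\mathrm r}=\{x_{-L}\notin\overline B_5\ \text{ or }\ |\xi_{-L}|>|\xi_0|\},\qquad
Y_{\mathrm b}=\{x_L\notin\overline B_5\ \text{ or }\ |\xi_L|>|\xi_0|\}.
$$
The subscripts stand for red-shift and blue-shift. By~\eqref{e:convex}, these sets cover $Y$. Furthermore, if $x_0,x_N\in\overline B_5$, then~\eqref{e:convex} gives
\begin{equation}\label{e:shift}
y\in Y_{\mathrm b}\ \Longrightarrow\ |\xi_N|>3|\xi_0|,\qquad
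\kappa^N(y)\in Y_{\mathrm r}\ \Longrightarrow\ |\xi_N|<\tfrac13|\xi_0|.
\end{equation}
In particular, no such ray goes from $Y_{\mathrm b}$ to $Y_{\mathrm r}$ in $N$ periods.

\subsection{Microlocal cutoffs}
Let $\mathcal H^s=H^{s+1}(\mathbb R^n)\times H^s(\mathbb R^n)$, with norm $\|\bullet\|_s$. Let $U$ and $U_0$ be the propagators of Cauchy data from $t=0$ to $t=2\pi$ for $P$ and for $\partial_t^2-\Delta$. They are bounded on each $\mathcal H^s$ and have finite speed of propagation. Orders of matrix operators are understood relative to the scale $\mathcal H^s$.

We use the decoupling of strictly hyperbolic equations~\cite[Chapters~VIII and~IX]{Taylor} in the following form. There are properly supported classical pseudodifferential operators $\Pi_\pm$ of order $0$, with $\Pi_++\Pi_-=I$, such that modulo smoothing operators:
\begin{itemize}
\item $\Pi_\pm^2=\Pi_\pm$ and $U\Pi_\pm=\Pi_\pm U$;
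\item $U\Pi_\pm$ is a Fourier integral operator of order $0$, associated with the ray flow on the corresponding component.
\end{itemize}
The full symbols of $\Pi_\pm$ are computed locally from the coefficients of $P$. This is why the same projections appear at $t=0$ and $t=2\pi$. It also shows that over $\{|x|>r_0\}$ they agree with the projections for $U_0$.

Define $\WF(g)\subset Y$ as the disjoint union of the wavefront sets of $\Pi_\pm g$. Then $\WF(Ug)\subset\kappa(\WF(g))$. For $\alpha=(\alpha_+,\alpha_-)\in C_0^\infty(Y)$ put
$$
\Op(\alpha)=\Pi_+\alpha_+(x,D_x)\Pi_++\Pi_-\alpha_-(x,D_x)\Pi_-,
$$
where $\alpha_\pm$ are extended homogeneously of degree $0$ for large $\xi$. We choose all kernels to be supported close to the diagonal. The operator $\Op(\alpha)$ does not enlarge wavefront sets. It is microlocally trivial outside $\supp\alpha$, and microlocally the identity outside $\supp(1-\alpha)$.

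Put $V=U-U_0$. By finite speed of propagation, the kernel of $V$ is supported in $B_0\times B_0$. Take $\chi_0\in C_0^\infty(B_1)$ equal to $1$ on $B_0$, take $\phi\in C_0^\infty(B_3)$ equal to $1$ on $B_2$, and define
$$
\Phi=\chi_0+(1-\chi_0)\Op(\phi).
$$
Then $\Phi-\Op(\phi)$ is smoothing, the kernel of $\Phi$ is supported in $B_4\times B_4$, and
\begin{equation}\label{e:VPhi}
V\Phi=V.
\end{equation}
We use $\Phi$ rather than a scalar cutoff because multiplying Cauchy data by a function couples the two components of $Y$.

\subsection{An anisotropic estimate}
Choose $\alpha_{\mathrm r},\alpha_{\mathrm b}\in C_0^\infty(Y)$, supported over $B_5$ and in $Y_{\mathrm r},Y_{\mathrm b}$ respectively, such that $\alpha_{\mathrm r}+\alpha_{\mathrm b}=1$ over a neighborhood of $\overline B_4$. Put $A_{\mathrm r}=\Op(\alpha_{\mathrm r})$ and $A_{\mathrm b}=\Op(\alpha_{\mathrm b})$. For $s\geq1$ define
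\begin{gather*}
\mathcal X_s=\{g\in\mathcal H^{-s}\mid\supp g\subset\overline B_4,\ A_{\mathrm r}g\in\mathcal H^s\},\\
\|g\|_{\mathcal X_s}=\|A_{\mathrm r}g\|_s+\|A_{\mathrm b}g\|_{-s}+\|g\|_{-s-1}.
\end{gather*}
The operator $I-A_{\mathrm r}-A_{\mathrm b}$ is smoothing on distributions supported in $\overline B_4$. Therefore this norm controls $\|g\|_{-s}$. It follows that $\mathcal X_s$ is a Banach space which embeds compactly into $\mathcal H^{-s-1}$. It contains all elements of $\mathcal H^s$ supported in $\overline B_4$.

\begin{prop}\label{l:anisotropic}
Put $\mathcal M=\Phi U^N$. There exists $C_0$ independent of $s$ such that
\begin{equation}\label{e:LY}
\|\mathcal Mg\|_{\mathcal X_s}\leq C_03^{-s}\|g\|_{\mathcal X_s}+C_s\|g\|_{-s-1},\qquad g\in\mathcal X_s.
\end{equation}
\end{prop}
\begin{proof}
Let $\alpha,\beta\in C_0^\infty(Y)$. For $\nu\in\mathbb R$, let $\theta_\nu$ be the supremum of $(|\xi_N|/|\xi_0|)^\nu$ over $\supp\alpha\cap\kappa^{-N}(\supp\beta)$. We claim that
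\begin{equation}\label{e:FIO}
\|\Op(\beta)\mathcal M\Op(\alpha)g\|_\nu\leq C\theta_\nu\|g\|_\nu+C_\nu\|g\|_{\nu-1},
\end{equation}
with $C$ independent of $\nu$. Indeed, modulo smoothing the operator on the left is a sum of two Fourier integral operators associated with canonical transformations. Conjugation by $\langle D_x\rangle^\nu$ multiplies their principal symbols by $(|\xi_N|/|\xi_0|)^\nu$. Such an operator $T$ of order $0$ is bounded, modulo an operator of order $-1$, by a constant times the supremum of its principal symbol. This follows because $T^*T$ is pseudodifferential; see~\cite[\S25.3]{Ho}. If the above intersection is empty, the operator is smoothing.

Take $\widetilde A_{\mathrm r},\widetilde A_{\mathrm b}$ whose symbols obey the same support conditions as $\alpha_{\mathrm r},\alpha_{\mathrm b}$ and equal $1$ near their supports. By~\eqref{e:shift}, $A_{\mathrm r}\mathcal MA_{\mathrm b}$ is smoothing. Hence, modulo smoothing operators applied to $g$,
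$$
A_{\mathrm r}\mathcal Mg=A_{\mathrm r}\mathcal M\widetilde A_{\mathrm r}A_{\mathrm r}g,\qquad
A_{\mathrm b}\mathcal Mg=A_{\mathrm b}\mathcal M\widetilde A_{\mathrm b}A_{\mathrm b}g+A_{\mathrm b}\mathcal MA_{\mathrm r}g.
$$
Apply~\eqref{e:FIO} to $A_{\mathrm r}\mathcal M\widetilde A_{\mathrm r}$ with $\nu=s$, and to $A_{\mathrm b}\mathcal M\widetilde A_{\mathrm b}$ with $\nu=-s$. In both cases $\theta_\nu\leq3^{-s}$ by~\eqref{e:shift}. Thus
$$
\|\mathcal Mg\|_{\mathcal X_s}\leq C3^{-s}\|g\|_{\mathcal X_s}+C_s\|A_{\mathrm r}g\|_{s-1}+C_s\|g\|_{-s-1}.
$$
By interpolation, the middle term is at most $3^{-s}\|A_{\mathrm r}g\|_s+C'_s\|g\|_{-s-1}$.
\end{proof}

\subsection{Reduction to a ball}
We now use the strong Huygens principle, as in the nontrapping theory~\cite{CS,Vainberg}. Since $n\geq3$ is odd, for each $\psi\in C_0^\infty(\mathbb R^n)$ we have
\begin{equation}\label{e:huygens}
\psi U_0^j\psi=0\quad\text{for all large }j.
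\end{equation}

\begin{lemm}\label{l:smoothing}
The operators $T_j=\mathcal M(I-\Phi)U_0^jV$, $j\geq0$, have smooth compactly supported kernels, and they vanish for large $j$.
\end{lemm}
\begin{proof}
The kernels of $\mathcal M(I-\Phi)$ and $V$ are compactly supported. Together with~\eqref{e:huygens}, this gives the support and vanishing statements.

Let $g$ be any distribution and let $y\in\WF((I-\Phi)U_0^jVg)$. Then $y$ lies outside $B_2$, on a free ray which was in $B_0$ at an earlier time. So this ray is moving away from the origin, and from then on it is also a ray of $P$. After $N$ more periods it satisfies $|x|\geq2\pi N>r_1+5$. Hence $T_jg$ is smooth. By the closed graph theorem, $T_j$ has a smooth kernel.
\end{proof}

\begin{prop}\label{l:renewal}
Let $f\in\mathcal H^s$ be compactly supported. For small $\zeta\in\mathbb C$ put $G(\zeta)=\sum_{k\geq0}\zeta^k\Phi U^kf$. Then
\begin{equation}\label{e:renewal}
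\mathcal A(\zeta)G(\zeta)=p(\zeta)f,\qquad
\mathcal A(\zeta):=I-\zeta^N\mathcal M-\sum_{j\geq0}\zeta^{N+1+j}T_j.
\end{equation}
Here, for $f$ supported in a fixed compact set, $p(\zeta)$ is a polynomial whose coefficients are bounded $\mathcal H^s\to\mathcal X_s$. The inverse $\mathcal A(\zeta)^{-1}$ on $\mathcal X_s$ is meromorphic in the disk $\{|\zeta|^N<3^s/C_0\}$, with poles of finite rank.
\end{prop}
\begin{proof}
Put $g_k=\Phi U^kf$. By induction on $k$ and~\eqref{e:VPhi},
\begin{equation}\label{e:dyson}
U^kf=U_0^kf+\sum_{j=0}^{k-1}U_0^jVg_{k-1-j}.
\end{equation}
Substituting this into $g_{k+N}=\mathcal Mg_k+\mathcal M(I-\Phi)U^kf$, we find
$$
g_{k+N}=\mathcal Mg_k+\sum_{j=0}^{k-1}T_jg_{k-1-j}+\mathcal M(I-\Phi)U_0^kf.
$$
Multiplying by $\zeta^{k+N}$ and summing over $k\geq0$ gives~\eqref{e:renewal}, with
$$
p(\zeta)=\sum_{k<N}\zeta^k\Phi U^k+\sum_{k\geq0}\zeta^{k+N}\mathcal M(I-\Phi)U_0^k.
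$$
By~\eqref{e:huygens}, only finitely many terms of the last sum act nontrivially on $f$.

For $\zeta$ in the stated disk, Proposition~\ref{l:anisotropic} and Lemma~\ref{l:smoothing} give
$$
\|g\|_{\mathcal X_s}\leq C_{s,\zeta}\big(\|\mathcal A(\zeta)g\|_{\mathcal X_s}+\|g\|_{-s-1}\big).
$$
Thus $\mathcal A(\zeta)$ has closed range and finite dimensional kernel. The index is constant on a connected family of such operators, and $\mathcal A(0)=I$. So $\mathcal A(\zeta)$ is Fredholm of index $0$, and the analytic Fredholm theorem~\cite[Appendix~C]{DZ} finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{t:upper} and~\ref{t:plane}}

We use the Floquet transform
$$
\hat u(\sigma)(t,x)=\sum_{l\in\mathbb Z}e^{i\sigma(t+2\pi l)}u(t+2\pi l,x).
$$
For $F\in L^2(\mathbb R\times\Omega)$ compactly supported in $t$, the transform $\hat F$ is entire, and $\widehat{EF}(\sigma)=\mathcal R(\sigma)\hat F(\sigma)$ when $\Im\sigma>\varepsilon_*$. For each $\eta\in\mathbb R$, the transform identifies $e^{\eta t}L^2(\mathbb R\times\Omega)$ with the square integrable families $\hat u(\mu+i\eta)$ such that $e^{-i\mu t}\hat u(\mu+i\eta)$ is $1$-periodic in $\mu$. If $I$ is any interval of length $1$, then
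\begin{equation}\label{e:plancherel}
u=\int_Ie^{-i(\mu+i\eta)t}\hat u(\mu+i\eta)\,d\mu,\qquad
\|e^{-\eta t}u\|^2_{L^2(\mathbb R\times\Omega)}=\int_I\|\hat u(\mu+i\eta)\|^2\,d\mu.
\end{equation}

We first combine Proposition~\ref{l:damped} with a determinant estimate. The multiplicity of a resonance is defined as the dimension of the space of residues of $e^{-i\sigma t}\mathcal R(\sigma)F(\sigma)$, where $F$ ranges over holomorphic $L^2$-valued germs.

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Fix $\varepsilon\in(0,1)$ and take $\Lambda$ and $\widetilde{\mathcal R}$ from Proposition~\ref{l:damped}. Let $Q$ be a cube containing $\supp\chi_1$ in its interior. Define
$$
\mathcal J(\sigma)=-i\Lambda\chi_1m\widetilde{\mathcal R}(\sigma),\qquad
\mathcal K(\sigma)=\mathcal J(\sigma)\chi_1.
$$
We view $\mathcal K$ as an operator on $L^2(\mathbb T\times Q)$, restricting its input to $\Omega$ and extending its output by zero. Then $\|\mathcal K(\sigma)g\|_X\leq C\varepsilon^{-5}\|g\|$.

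Let $\Pi$ be the projection onto the Fourier modes of $\mathbb T\times Q$ with $|k|\leq J$ and $|\xi|\leq J$. Since $w(k)^{-1}+w(k)|\xi|^2\geq\max(|k|,|\xi|)$, we have
\begin{equation}\label{e:tail}
\|(I-\Pi)\mathcal K(\sigma)\|\leq C\varepsilon^{-5}J^{-1/2},\qquad\sigma\in\Sigma_\varepsilon.
\end{equation}
In particular, $\mathcal K(\sigma)$ is compact.

For $u\in X$, the equation $P(\sigma)u=F$ is equivalent to $\widetilde P(\sigma)u=F+\chi_1g$ with $g=-i\Lambda\chi_1mu$. This in turn is equivalent to
$$
u=\widetilde{\mathcal R}(\sigma)(F+\chi_1g),\qquad(I-\mathcal K(\sigma))g=\mathcal J(\sigma)F.
$$
Suppose that $\sigma\in\Sigma_\varepsilon$ and $\Im\sigma>\varepsilon_*$. Given $g$, put $u=\mathcal R(\sigma)\chi_1g$ and $g'=g-i\Lambda\chi_1mu$. Then $\widetilde P(\sigma)u=\chi_1g'$, so $(I-\mathcal K(\sigma))g'=g$. Thus $I-\mathcal K(\sigma)$ is surjective, hence invertible. At $\sigma_0=i(\varepsilon_*+1)$ this argument also gives
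\begin{equation}\label{e:anchor}
\|(I-\mathcal K(\sigma_0))^{-1}\|\leq C\varepsilon^{-2}.
\end{equation}
It follows that for $\Im\sigma>\varepsilon_*$,
\begin{equation}\label{e:continuation}
\mathcal R(\sigma)=\widetilde{\mathcal R}(\sigma)+\widetilde{\mathcal R}(\sigma)\chi_1(I-\mathcal K(\sigma))^{-1}\mathcal J(\sigma).
\end{equation}
By the analytic Fredholm theorem, the right-hand side is meromorphic in the interior of $\Sigma_\varepsilon$, with poles of finite rank. Since $\varepsilon$ is arbitrary and $\mathcal R(\sigma+1)=e^{it}\mathcal R(\sigma)e^{-it}$, we obtain the continuation to $\{\Im\sigma>0\}$.

To count the poles, take $J$ to be a large multiple of $\varepsilon^{-10}$. By~\eqref{e:tail}, the operator $\mathcal K'=(I-\Pi)\mathcal K$ has norm at most $\frac12$. The rank of $\Pi$ is $d\leq C\varepsilon^{-10(n+1)}$, and
$$
I-\mathcal K=(I-\mathcal T)(I-\mathcal K'),\qquad\mathcal T:=\Pi\mathcal K(I-\mathcal K')^{-1}.
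$$
The operator $I-\mathcal T$ is block triangular. Its diagonal blocks are the identity and the $d\times d$ matrix $I-\Pi\mathcal T\Pi$, whose determinant we call $\mathcal F(\sigma)$.

By~\eqref{e:continuation}, each residue of $e^{-i\sigma t}\mathcal R(\sigma)F(\sigma)$ is a linear function of the polar part of $(I-\Pi\mathcal T(\sigma)\Pi)^{-1}y(\sigma)$, for some holomorphic vector $y$. By the Smith normal form, these polar parts form a space whose dimension is the order of vanishing of $\mathcal F$. It therefore suffices to count the zeros of $\mathcal F$.

We have $\|\mathcal T\|\leq C\varepsilon^{-5}$. At $\sigma_0$, the operator $(I-\mathcal T)^{-1}=(I-\mathcal K')(I-\mathcal K)^{-1}$ has norm at most $C\varepsilon^{-2}$ by~\eqref{e:anchor}. Therefore
$$
\sup_{\Sigma_\varepsilon}\log|\mathcal F|-\log|\mathcal F(\sigma_0)|\leq Cd\log(2/\varepsilon).
$$
By Jensen's formula, the left-hand side bounds the sum over the zeros of $\mathcal F$ of the Green function of the rectangle $\Sigma_\varepsilon$ with pole at $\sigma_0$. This Green function is at least $C^{-1}\varepsilon$ on $\{|\Re\sigma|\leq1,\ \varepsilon\leq\Im\sigma\leq\varepsilon_*\}$, and there are no poles with $\Im\sigma>\varepsilon_*$. The number of resonances in~\eqref{e:count} is thus at most $Cd\varepsilon^{-1}\log(2/\varepsilon)\leq C\varepsilon^{-10n-12}$.

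It remains to prove~\eqref{e:expansion-1}. Take $\vartheta\in C^\infty(\mathbb R)$ with $\vartheta=0$ for $t\leq-1$ and $\vartheta=1$ for $t\geq0$. Then $\vartheta u=EF$, where $F=[P,\vartheta]u$ is compactly supported in $t$ and $\|F\|_{L^2}\leq C\|f\|_{H^1\times L^2}$.

Write $\vartheta u$ by~\eqref{e:plancherel} with $\eta=\varepsilon_*+1$. The integrand $e^{-i\sigma t}\mathcal R(\sigma)\hat F(\sigma)$ is $1$-periodic in $\sigma$. Choose $\varepsilon'\in[\varepsilon/2,\varepsilon]$ and $I$ so that there are no resonances on the boundary of $I+i[\varepsilon',\eta]$, and move the contour down to $\Im\sigma=\varepsilon'$. The vertical sides cancel.

The residues are Floquet solutions, since applying $P$ to the integrand gives a holomorphic function of $\sigma$. Their sum $v$ lies in a space which does not depend on $u$. By~\eqref{e:count}, this space has dimension $\mathcal O(\varepsilon^{-10n-12})$. Finally, \eqref{e:plancherel} on the new contour gives $\|e^{-\varepsilon't}(\vartheta u-v)\|_{L^2}\leq C_\varepsilon\|F\|_{L^2}$, which implies~\eqref{e:expansion-1}.
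\end{proof}

The second theorem follows from Proposition~\ref{l:renewal} and Cauchy's formula:

\begin{proof}[Proof of Theorem~\ref{t:plane}]
For compactly supported $f\in\mathcal H^s$ and small $\zeta$, put $\mathcal U(\zeta)f=\sum_{k\geq0}\zeta^kU^kf$. By~\eqref{e:dyson} and~\eqref{e:renewal},
$$
\mathcal U(\zeta)f=\sum_{k\geq0}\zeta^kU_0^kf+\sum_{j\geq0}\zeta^{j+1}U_0^jV\mathcal A(\zeta)^{-1}p(\zeta)f.
$$
On each compact set both sums are finite, by~\eqref{e:huygens}. Hence $\mathcal U(\zeta)f$ continues meromorphically to $\{|\zeta|^N<3^s/C_0\}$, with values in $\mathcal H^{-s}_{\mathrm{loc}}$. At each pole, its polar parts lie in a finite dimensional space independent of $f$. The identity $(I-\zeta U)\mathcal U(\zeta)f=f$ persists under continuation.

Given $A$, choose $s\leq C(1+A)$ such that this disk contains $\{|\zeta|\leq2e^{2\pi A}\}$. Choose a circle $\{|\zeta|=\varrho\}$ free of poles, with $e^{2\pi A}\leq\varrho\leq2e^{2\pi A}$. For $k\geq0$, Cauchy's formula gives
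$$
U^kf=v_k+\frac1{2\pi i}\oint_{|\zeta|=\varrho}\mathcal U(\zeta)f\,\frac{d\zeta}{\zeta^{k+1}},\qquad
v_k:=-\sum_{0<|\zeta_j|<\varrho}\operatorname*{Res}_{\zeta=\zeta_j}\frac{\mathcal U(\zeta)f}{\zeta^{k+1}},
$$
where $\zeta_j$ are the poles. The above identity implies that $Uv_k=v_{k+1}$. So $v_k$ are the Cauchy data at $t=2\pi k$ of a solution $v$. This solution is a sum of Floquet solutions with $e^{2\pi i\sigma}=\zeta_j$, and it lies in a fixed finite dimensional space. The integral is $\mathcal O(\varrho^{-k})\|f\|_s$ in $\mathcal H^{-s}_{\mathrm{loc}}$. Propagating for at most one more period gives~\eqref{e:expansion-2}.

Finally, let $F\in C_0^\infty(\mathbb T\times\mathbb R^n)$. Take $\vartheta\in C_0^\infty((-\infty,0))$ such that $\sum_l\vartheta(t+2\pi l)=1$. Then $\mathcal R(\sigma)F=\hat u(\sigma)$, where $u=E(\vartheta e^{-i\sigma t}F)$. The Cauchy data $f(\sigma)$ of $u$ at $t=0$ are smooth, supported in a fixed compact set, and entire in $\sigma$.

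For $t\in[0,2\pi)$, the terms of $\hat u$ with $l<0$ are finite in number and entire. The remaining terms add up to $e^{i\sigma t}$ times the solution with Cauchy data $\mathcal U(e^{2\pi i\sigma})f(\sigma)$. Since $s$ is arbitrary, this continues $\mathcal R(\sigma)F$ meromorphically to $\mathbb C$, with poles of finite rank.
\end{proof}

\appendix
\section*{Appendix: A class of examples}
\setcounter{section}{1}
\setcounter{equation}{0}

Let $a=1$, $b=0$, and assume the condition of Morawetz type
\begin{equation}\label{e:morawetz}
2c-x\cdot\nabla_xc>0\quad\text{for all }(t,x).
\end{equation}
Rays are the trajectories of the time-dependent Hamiltonians $\pm H$, where $H=(c\,\xi\cdot\xi)^{1/2}$. Along a trajectory of $H$,
$$
\frac d{dt}(x\cdot\xi)=\frac{(2c-x\cdot\nabla_xc)\,\xi\cdot\xi}{2H}\geq C^{-1}|\xi|.
$$
If $x$ and $\xi$ were both bounded, then $|\xi|$ would be integrable on $\mathbb R$. The derivative of $\log|\xi|$ is bounded, so $|\xi|$, and with it $x\cdot\xi$, would tend to $0$ as $t\to\pm\infty$. This is impossible because $x\cdot\xi$ is strictly increasing. The same argument applies to $-H$. Thus~\eqref{e:morawetz} implies~\eqref{e:H}.

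We now show that~\eqref{e:morawetz} allows trapping. Use cylindrical coordinates $x=(r\cos\theta,r\sin\theta,x')$, and let $(\xi_r,\xi_\theta,\xi')$ be the components of $\xi$ in the associated orthonormal frame. Fix $\psi\in C_0^\infty(\{r>\frac12\})$ equal to $1$ near the circle $\{r=1,\ x'=0\}$. For small $\beta>0$ such that $\nu=2\beta^{-2}$ is an integer, put
$$
c\,\xi\cdot\xi=|\xi|^2+\psi(x)\big(k\xi_\theta^2-2\beta\xi_r\xi_\theta\big),\qquad
k=\beta^2-\beta\sin\big(\nu(\theta-t)\big).
$$
The angle $\theta$ and the frame are homogeneous of degree $0$ in $x$, so $x\cdot\nabla_x$ acts only on $\psi$. Hence $c=I+\mathcal O(\beta)$, and~\eqref{e:morawetz} holds for small $\beta$.

Near the circle, in the canonical momenta $p_r=\xi_r$ and $p_\theta=r\xi_\theta$, we have
$$
H^2=p_r^2+(1+k)r^{-2}p_\theta^2-2\beta r^{-1}p_rp_\theta+|\xi'|^2.
$$
Consider the points where $r=1$, $\theta=t$, $x'=\xi'=0$, and $p_r=\beta p_\theta>0$. There $H=p_\theta$, and Hamilton's equations read
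$$
\dot r=0,\qquad\dot\theta=1,\qquad\dot p_r=p_\theta,\qquad\dot p_\theta=p_\theta/\beta,\qquad\dot x'=\dot\xi'=0.
$$
Therefore
$$
r=1,\qquad\theta=t,\qquad p_r=\beta e^{t/\beta},\qquad p_\theta=e^{t/\beta},\qquad x'=\xi'=0
$$
is a trapped ray whose frequency grows exponentially. Theorem~\ref{t:plane} applies to this operator, while the nontrapping theory does not.

\end{document}
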